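# Algebraic $K$-theory of matroids and of the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the algebraic $K$-theory of several proto-exact categories of matroids, which are non-split enlargements of the category of vector spaces over $\mathbb F_1$. The $K$-theory spectrum of all matroids is $\mathbb S\vee H\mathbb Z$, and that of matroids represented over a field $k$ is $\mathbb S\vee K(k)$. Our main result is that, in positive degrees, the $K$-groups of graphic matroids agree with those of $\mathbb Z$ up to finite groups. The rational generators are the odd wheels. In particular, the Borel classes in the $K$-theory of $\mathbb Z$ are defined over the regular partial field $\mathbb F_1^{\pm}$.

**Contents.** Introduction. 1. Background material. 2. $K$-theory of matroids and configurations. 3. Rational $K$-theory and regulators. 4. $K$-theory of graphic matroids.

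## Introduction

This paper is about the algebraic $K$-theory of matroids, viewed as linear algebra over the field $\mathbb F_1$ with one element. We compute it completely for the category of all matroids and for matroids represented over a field. For graphic matroids we compute it up to finite groups, and the answer is the $K$-theory of $\mathbb Z$.

A guiding idea of $\mathbb F_1$-geometry is that arithmetic invariants of $\mathbb Z$ should arise from combinatorics by base change. Eberhardt, Lorscheid and Young [ELY] determined the $K$-theory of vector bundles on every integral monoid scheme. Because all conflations of such bundles split, the result is assembled from the spaces $\mathbb Z\times B(\mu\wr\Sigma_\infty)^+$, where $\mu$ is a group of units. Haesemeyer and Weibel [HW] have since modified this theory so that it satisfies Zariski descent. On $\operatorname{Spec}\mathbb F_1$, both theories give the stable homotopy groups of spheres $\pi_i^s$, which are finite for $i\geq1$. Neither therefore reaches the classes of infinite order in $K_5(\mathbb Z),K_9(\mathbb Z),\dots$ found by Borel [Bo], whose regulators involve $\zeta(3),\zeta(5),\dots$. We show that these classes appear once non-split conflations are admitted.

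The reader may keep the following picture in mind. An $\mathbb F_1$-vector space is a finite set, and a matroid $M$ is a finite set with a notion of linear dependence. Each subset $A$ gives a conflation $M|A\rightarrowtail M\twoheadrightarrow M/A$, which usually does not split. Regular matroids, taken with signs, are the points of Grassmannians over the $\mathbb F_1$-algebra $\mathbb F_1^\pm=\{0,\pm1\}$ [BL]. Graphic matroids are those formed by differences of basis vectors.

In Section 1 we fix definitions. Eppolito, Jun and Szczesny [EJS] showed that matroids form a proto-exact category $\mathsf{Mat}$, that $K_0(\mathsf{Mat})\simeq\mathbb Z^2$, and that $\pi_i^s$ injects into $K_i(\mathsf{Mat})$. This is the $K$-theory we study; it differs from the $K$-theory of an individual matroid defined in [HW]. In Section 2 we complete their calculation.

**Theorem 1** (Theorem 2.3). *The ground set and the rank induce a homotopy equivalence*
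$$\mathcal K(\mathsf{Mat})\simeq(\mathbb Z\times B\Sigma_\infty^+)\times\mathbb Z.$$
*In particular, $K_i(\mathsf{Mat})\simeq\pi^s_i$ for all $i\geq1$.*

The same argument shows that matroids represented over a field recover Quillen's $K$-theory.

**Theorem 2** (Theorem 2.3). *Let $k$ be a field, let $\mu\subset k^\times$ be a subgroup, and let $\mathsf{Mat}_{k,\mu}$ be the category of vector configurations over $k$, in which vectors may be rescaled by $\mu$. Then*
$$\mathcal K(\mathsf{Mat}_{k,\mu})\simeq\big(\mathbb Z\times B(\mu\wr\Sigma_\infty)^+\big)\times\mathcal K(k).$$

The first factor is the $K$-theory of the pointed monoid $\mathbb F_1[\mu]$ computed in [ELY]. The proof combines Quillen's rank filtration [Q2] with general position, in the tradition of the Grassmannian complexes of Suslin and Goncharov (see [Go]).

In Sections 3 and 4 we turn to the category $\mathsf{Gr}$ of graphic matroids, where general position is unavailable. Its signed version $\mathsf{Gr}^\pm$ is a subcategory of the category $\mathsf{Reg}^\pm$ of matroids over $\mathbb F_1^\pm$, and has a base change functor to free $\mathbb Z$-modules.

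**Theorem 3** (Theorem 4.6). *For every $i\geq1$, the homomorphisms*
$$K_i(\mathsf{Gr})\longleftarrow K_i(\mathsf{Gr}^\pm)\longrightarrow K_i(\mathbb Z)$$
*have finite kernel and cokernel. For odd $r\geq3$, the group $K_{2r-1}(\mathsf{Gr})\otimes\mathbb Q$ is spanned by the wheel with $r$ spokes.*

As an application, $K_i(\mathsf{Reg}^\pm)\to K_i(\mathbb Z)$ has finite cokernel for all $i$. We do not know whether its kernel is finite, and we do not determine the torsion in Theorem 3.

Several earlier ideas enter the proof. Chain complexes of matroids were studied in [ABGW] and, more recently, by Bruce, Bucciarelli and Zacovic [BBZ], who prove rational acyclicity results and whose computer calculations single out the odd wheels. Brown, Chan, Galatius and Payne [BCGP] introduced a $K$-theory of graphs with a map to $K(\mathbb Z)$. Our regulator is Brown's canonical integral [Br], and we rely on its evaluation on wheels by Brown and Schnetz [BS]. The homology of the complexes of $2$-connected and $3$-connected graphs was found in [BBLSW], [Tu] and [Jo]; see also [KWZ] for related graph complexes. Section 4 adapts this circle of arguments to take account of symmetries and of the passage from a graph to its matroid.

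## 1. Background material

In this section we collect the facts about matroids and classifying spaces that will be used later.

### 1.1. Matroids and configurations

Our reference for matroids is [Ox]. All matroids are finite. We write $E(M)$ for the ground set, $M|A$ for restriction, $M/C$ for contraction and $M\setminus e$ for deletion. Let $\mathsf{Mat}$ be the proto-exact category of [EJS], and $\mathsf{Gr}$ its full subcategory of graphic matroids. Only isomorphisms, restrictions and contractions matter for $K$-theory.

**Definition.** Let $k$ be a field and $\mu\subset k^\times$ a subgroup. A *$(k,\mu)$-configuration* $M$ is a finite family $(v_e)_{e\in E}$ spanning a $k$-vector space $V$. An isomorphism consists of a bijection $f:E\to E'$, scalars $\lambda_e\in\mu$ and a linear isomorphism $\phi:V\to V'$ with $\phi(v_e)=\lambda_ev'_{f(e)}$. The restriction $M|A$ is the family $(v_e)_{e\in A}$ in its span $\langle A\rangle$. The contraction $M/C$ is the image of $(v_e)_{e\notin C}$ in $V/\langle C\rangle$.

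We denote this category by $\mathsf{Mat}_{k,\mu}$. Equivalently, a configuration is an equivariant map from a finitely generated free $\mathbb F_1[\mu]$-module to $V$ whose image spans.

An $(\mathbb R,\pm1)$-configuration is *unimodular* if all bases of $V$ contained in it generate the same lattice $\Lambda(M)$. Such configurations form the subcategory $\mathsf{Reg}^\pm$, and those whose matroid is graphic form $\mathsf{Gr}^\pm$. The assignment $M\mapsto\Lambda(M)$ takes restrictions to direct summands and contractions to the corresponding quotients. This is the base change functor.

We use the following results, all of which can be found in [Ox].

* **(M1)** Binary matroids are uniquely representable over $\mathbb F_2$. A regular matroid has a unimodular representation, unique up to signs (Camion). Hence $\mathsf{Gr}^\pm\to\mathsf{Gr}$ is bijective on isomorphism classes and surjective on automorphism groups.
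* **(M2)** If $M$ is connected and $e\in E(M)$, then $M\setminus e$ or $M/e$ is connected (Tutte).
* **(M3)** The two parts of a $2$-sum decomposition of a connected matroid are isomorphic to minors of it. A parallel connection of graphic matroids is graphic.
* **(M4)** Say that two partitions into two parts *cross* if all four intersections are non-empty. A connected matroid which is not $3$-connected, a circuit or a cocircuit has a $2$-separation crossed by no other. Any edge of the Cunningham–Edmonds tree decomposition gives one [Ox, §8.3].
* **(M5)** A $3$-connected graphic matroid of rank $r\geq3$ is the matroid of a simple $3$-connected graph on $r+1$ vertices, and conversely. Every isomorphism between such matroids comes from a unique isomorphism of graphs (Whitney).

### 1.2. Algebraic $K$-theory of matroids

Let $\mathcal M$ be $\mathsf{Mat}$, $\mathsf{Mat}_{k,\mu}$, or a non-empty full subcategory of one of these which is closed under isomorphisms, minors and direct sums. The category $Q(\mathcal M)$ has the same objects as $\mathcal M$. A morphism $N\to M$ is a pair of subsets $C\subset A\subset E(M)$ together with an isomorphism $N\simeq(M|A)/C$. The slice category over $M$ is thus equivalent to the poset of such pairs, ordered by
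$$(C,A)\leq(C',A')\iff C'\subset C\ \text{ and }\ A\subset A'.$$
As in [ELY, §1.2], set $\mathcal K(\mathcal M)=\Omega BQ(\mathcal M)$ and $K_i(\mathcal M)=\pi_i\mathcal K(\mathcal M)$. By edgewise subdivision, this agrees with the Waldhausen construction used in [EJS]. Direct sum makes $BQ(\mathcal M)$ a connected infinite loop space.

Let $\mathcal F$ be the category of finitely generated free $\mathbb F_1[\mu]$-modules, where $\mu=1$ in the case of $\mathsf{Mat}$. We identify these modules with the objects of rank zero. By [ELY, §2.2],
$$\mathcal K(\mathcal F)\simeq\mathbb Z\times B(\mu\wr\Sigma_\infty)^+.\tag{1}$$

### 1.3. Classifying spaces

We call a functor a homotopy equivalence if it induces one on classifying spaces. We use Quillen's Theorem A [Q1], and Thomason's theorem that the Grothendieck construction computes homotopy colimits [Th]. A *sieve* is a full subcategory which contains the source of every morphism whose target it contains.

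**Lemma 1.1.** *Let $\mathcal Q'$ be a sieve in $\mathcal Q$, let $\mathcal Q''$ be the full subcategory on the remaining objects, and let $\mathcal A$ be the category of arrows from $\mathcal Q'$ to $\mathcal Q''$. Then $B\mathcal Q$ is the homotopy pushout of $B\mathcal Q'\leftarrow B\mathcal A\to B\mathcal Q''$.*

*Proof.* The Grothendieck construction of this span maps to $\mathcal Q$, and we apply Theorem A. The comma category under $q\in\mathcal Q''$ has an initial object. The comma category under $q\in\mathcal Q'$ is the Grothendieck construction of $q\downarrow\mathcal Q'\leftarrow q\downarrow\mathcal A\to q\downarrow\mathcal Q''$. The first of these categories is contractible, and the second arrow has a left adjoint. ∎

## 2. $K$-theory of matroids and configurations

In this section we prove Theorems 1 and 2 together. If $\mathcal M=\mathsf{Mat}_{k,\mu}$, let $\mathcal P$ be the category of finite-dimensional $k$-vector spaces.

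If $\mathcal M=\mathsf{Mat}$, let $\mathcal P$ be the monoid $\mathbb N$. We regard $r\in\mathbb N$ as a "space" with no automorphisms and with "subspaces" $0<1<\dots<r$, and we interpret the span of a subset as its rank. A morphism $r'\to r$ in $Q(\mathbb N)$ is a decomposition $r=a+r'+b$. Thus $Q(\mathbb N)$ is the twisted arrow category of $\mathbb N$, and $BQ(\mathbb N)\simeq B\mathbb N\simeq S^1$.

In both cases, the ground set and the span define a symmetric monoidal functor
$$\Phi:Q(\mathcal M)\to Q(\mathcal F)\times Q(\mathcal P).$$

### 2.1. General position

Fix $r\geq1$. An *embedding* is an isomorphism onto a restriction. Let $\mathcal L$ be the category of loopless objects of rank $r$ and their embeddings. We form two Grothendieck constructions over $\mathcal L$.

* $\mathcal L^\circ$ consists of pairs $(M,A)$, where $A\subset E(M)$ is non-empty and does not span. The subsets $A$ are ordered by inclusion.
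* $\mathcal L^\partial$ consists of triples $(M,C,A)$ such that $(M|A)/C$ has rank less than $r$. The pairs $(C,A)$ are ordered as in Section 1.2.

Similarly, let $\mathcal V$ be the groupoid of spaces $V$ of rank $r$ in $\mathcal P$. Let $\mathcal V^\circ$ consist of pairs $(V,U)$ with $0\neq U\subsetneq V$, and let $\mathcal V^\partial$ consist of triples $(V,U_1\subset U_2)$ with $(U_1,U_2)\neq(0,V)$.

**Lemma 2.1.** *Taking spans gives homotopy equivalences $\mathcal L\to\mathcal V$ and $\mathcal L^\circ\to\mathcal V^\circ$.*

*Proof.* For $r=1$ the categories $\mathcal L^\circ$ and $\mathcal V^\circ$ are empty, so in the second assertion we assume $r\geq2$.

Consider first configurations. The comma category over $V$ consists of spanning families of non-zero vectors in $V$. If $B$ is a fixed basis, the natural embeddings $M\to M\sqcup B\leftarrow B$ contract it. The comma category over $(V,U)$ consists of such families with a non-empty subfamily $A$ lying in $U$. Choose $B$ to contain a vector $b\in U$, and use
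$$(M,A)\to(M\sqcup B,A\sqcup\{b\})\leftarrow(B,\{b\}).$$
Theorem A gives both assertions.

For matroids, $\mathcal V$ is a point and $\mathcal V^\circ$ is the chain $1<\dots<r-1$. We must therefore show that $\mathcal L$ and $\mathcal L^\circ$ are contractible. Let $B_s$ be the free matroid on $s\geq1$ elements. If $M$ is loopless of rank at most $s$, let $G_s(M)$ be the truncation of $M\oplus B_s$ to rank $s$. It is loopless of rank $s$, it is functorial for embeddings, and there are natural embeddings
$$M\to G_s(M)\leftarrow B_s.$$
With $s=r$ they contract $\mathcal L$. With $s=r-1$ they contract the category $\mathcal N$ of non-empty loopless matroids of rank less than $r$ and their embeddings.

It remains to apply Theorem A to the functor $\mathcal L^\circ\to\mathcal N$, $(M,A)\mapsto M|A$. The comma category under $N$ retracts, by shrinking $A$ to the image of $N$, onto the category of embeddings $N\to M$ with $M\in\mathcal L$. The latter is contracted by $M\to G_r(M)\leftarrow G_r(N)$. ∎

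**Lemma 2.2.** *Taking spans gives a homotopy equivalence $\mathcal L^\partial\to\mathcal V^\partial$.*

*Proof.* Since its objects are loopless, $\mathcal L^\partial$ is the union of the two sieves defined by "$C\neq\emptyset$" and by "$A$ does not span". They are the preimages of the sieves "$U_1\neq0$" and "$U_2\neq V$", which cover $\mathcal V^\partial$. It suffices to treat the two sieves and their intersection.

For fixed $M$ with ground set $E$, the first sieve is contracted by $(C,A)\leq(C,E)\geq(E,E)$, and the second by $(C,A)\leq(\emptyset,A)\geq(\emptyset,\emptyset)$. So both project to $\mathcal L$ by homotopy equivalences. For fixed $M$, the intersection is the poset of intervals in the poset of non-empty non-spanning subsets. Hence $(M,C,A)\mapsto(M,A)$ is a homotopy equivalence from the intersection to $\mathcal L^\circ$. The same statements hold for $\mathcal V^\partial$, compatibly with spans. Lemma 2.1 completes the proof. ∎

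### 2.2. The rank filtration

**Theorem 2.3.** *The functor $\Phi$ is a homotopy equivalence. Consequently, there are equivalences of infinite loop spaces*
$$\mathcal K(\mathsf{Mat})\simeq\mathcal K(\mathbb F_1)\times\mathbb Z,\qquad\mathcal K(\mathsf{Mat}_{k,\mu})\simeq\mathcal K(\mathbb F_1[\mu])\times\mathcal K(k).$$

*Proof.* Filter the source and target of $\Phi$ by the sieves of objects of rank at most $r$, using the rank of the second component in the target. For $r=0$, both sieves are $Q(\mathcal F)$. We proceed by induction and apply Lemma 1.1 to the inclusion of rank $<r$ into rank $\leq r$.

An object of rank $r$ is canonically $L\oplus M$, where $L$ consists of loops and $M\in\mathcal L$. A morphism of $Q(\mathcal M)$ which preserves the rank contracts only loops and retains a spanning set. The subcategory of objects of rank exactly $r$ is therefore equivalent to $Q(\mathcal F)\times\mathcal L$. Its counterpart in the target is $Q(\mathcal F)\times\mathcal V$.

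Likewise, the category of arrows from rank $<r$ to rank $r$ is equivalent to $\operatorname{Ar}Q(\mathcal F)\times\mathcal L^\partial$, where $\operatorname{Ar}$ denotes the arrow category. Its counterpart is $\operatorname{Ar}Q(\mathcal F)\times\mathcal V^\partial$.

On both products, $\Phi$ has the form
$$(a,y)\longmapsto(a\oplus g(y),\,p(y)),$$
where $g$ takes ground sets and $p$ takes spans. The classifying spaces of $Q(\mathcal F)$ and $\operatorname{Ar}Q(\mathcal F)$ are connected $H$-spaces, so the shear $(a,y)\mapsto(a\oplus g(y),y)$ is a homotopy equivalence. So is $p$, by Lemmas 2.1 and 2.2. Homotopy invariance of homotopy pushouts gives the inductive step, and the union over $r$ gives the theorem. ∎

Together with (1) and the Barratt–Priddy–Quillen theorem, this proves Theorems 1 and 2.

**Example.** By (M1), the $K$-theory of binary matroids is that of $\mathsf{Mat}_{\mathbb F_2,1}$. Quillen's calculation for finite fields shows that its $i$-th group, for $i\geq 1$, is $\pi_i^s$ if $i$ is even and $\pi_i^s\oplus\mathbb Z/(2^j-1)$ if $i=2j-1$.

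## 3. Rational $K$-theory and regulators

In this section we describe rational $K$-groups by a chain complex, and construct a real-valued cocycle on it.

### 3.1. The deletion–contraction complex

Assume that the objects of $\mathcal M$ have finite automorphism groups. Let $C(\mathcal M)$ be the rational vector space with a generator $[M]$ of degree $|E(M)|$ for each object with an ordered ground set. An isomorphism identifies two generators up to the sign of the induced permutation. For the ordering $e_1,e_2,\dots$, set
$$d[M]=\sum_j(-1)^{j-1}\big([M\setminus e_j]-[M/e_j]\big).$$

Direct sum makes $C(\mathcal M)$ a differential graded algebra. Since objects decompose uniquely into connected components, it is the free graded-commutative algebra on the span of the connected objects. Let $\overline C(\mathcal M)$ be its complex of indecomposables. It is obtained by setting the empty object and all disconnected objects equal to zero.

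**Proposition 3.1.** *There are natural isomorphisms $K_i(\mathcal M)\otimes\mathbb Q\simeq H_{i+1}(\overline C(\mathcal M))$. If $\mathcal M$ has finitely many isomorphism classes of each size, then $K_i(\mathcal M)$ is finitely generated.*

*Proof.* Associate to $M$ the cube $[0,1]^{E(M)}$. A pair $(C,A)$ determines the face whose coordinates are $0$ on $C$ and $1$ outside $A$. This makes the cube a functor on $Q(\mathcal M)$. Its cellular chains resolve the constant functor $\mathbb Z$, and the term of degree $p$ is
$$\bigoplus_{[N],\ |E(N)|=p}\mathbb Z[\operatorname{Hom}(N,-)]\otimes_{\operatorname{Aut}N}\det(N),$$
where $\det(N)$ is the sign character of the action on $E(N)$. The group $\operatorname{Aut}N$ acts freely on each $\operatorname{Hom}(N,M)$, so we obtain a spectral sequence
$$E^1_{p,q}=\bigoplus_{[N],\ |E(N)|=p}H_q(\operatorname{Aut}N;\det(N))\ \Longrightarrow\ H_{p+q}(BQ(\mathcal M)).$$
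Under the finiteness hypothesis, the homology of the connected $H$-space $BQ(\mathcal M)$ is finitely generated in each degree. The same then holds for its homotopy groups.

Rationally, the spectral sequence reduces to $H_*(BQ(\mathcal M);\mathbb Q)\simeq H_*(C(\mathcal M))$. This is an isomorphism of algebras, because the cube of a direct sum is the product of the cubes. By the Milnor–Moore theorem, the algebra is free graded-commutative on $\pi=\pi_*BQ(\mathcal M)\otimes\mathbb Q$. Choosing representing cycles gives a quasi-isomorphism $(\operatorname{Sym}\pi,0)\to C(\mathcal M)$. Both sides are free on generators of positive degree, and hence are cofibrant commutative chain algebras. The induced map $\pi\to\overline C(\mathcal M)$ on indecomposables is therefore a quasi-isomorphism. On homology it is the Hurewicz map followed by the projection, so it is natural. ∎

By (M1), the map $C(\mathsf{Gr}^\pm)\to C(\mathsf{Gr})$ is an isomorphism. If two elements of a matroid are in series or in parallel, their transposition is an automorphism, and the matroid is zero in $C(\mathsf{Gr})$.

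**Example.** Let $W_r$, $r\geq3$, be the matroid of the wheel with $r$ spokes. Each of its $2r$ edges lies in a triangle and meets a trivalent vertex. So every single-element contraction has a parallel pair, and every single-element deletion has a series pair. Hence $d[W_r]=0$ in $C(\mathsf{Gr})$.

### 3.2. A regulator

Fix an odd integer $m\geq3$. Let $M$ be an $(\mathbb R,\pm1)$-configuration on $E$, and let $Y$ be the matrix of its vectors in some basis of $V$. For $t\in\mathbb R_{>0}^E$, put
$$X=Y\operatorname{diag}(t)Y^{\mathsf T},\qquad\omega_M=\operatorname{tr}\big((X^{-1}dX)^m\big).$$
This form does not depend on the basis of $V$ or on the signs of the vectors. It is closed, because a positive even power of a matrix of $1$-forms has trace zero.

Write $t_e=s_e^2$. Let $\Pi$ be the orthogonal projection of $\mathbb R^E$ onto the row space of $Y\operatorname{diag}(s)$, and let $\Theta=\operatorname{diag}(d\log t_e)$. Cyclicity of the trace gives $\omega_M=\operatorname{tr}((\Pi\Theta)^m)$. For any scalar $1$-form $\theta$, we have
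$$\operatorname{tr}\big((\Pi(\Theta+\theta))^m\big)-\operatorname{tr}\big((\Pi\Theta)^m\big)=m\,\theta\wedge\operatorname{tr}\big((\Pi\Theta)^{m-1}\big)=0.\tag{2}$$
In particular, $\omega_M$ descends to $\mathbb R^E_{>0}/\mathbb R_{>0}$.

Compactify this quotient to the permutohedron $P_E$, a manifold with corners. It has one chart for each ordering $e_1,e_2,\dots$ of $E$, with coordinates $x_j=s_{e_{j+1}}/s_{e_j}\in[0,\infty)$. Its facets are indexed by the proper non-empty subsets $S\subset E$. The facet $x_j=0$ corresponds to $S=\{e_1,\dots,e_j\}$ and is isomorphic to $P_S\times P_{E\setminus S}$.

The next two statements are Brown's convergence theorem and Stokes formula [Br], proved here for arbitrary real configurations.

**Lemma 3.2.** *The form $\omega_M$ extends smoothly to $P_E$. Its restriction to the facet indexed by $S$ is $\omega_{M|S}+\omega_{M/S}$.*

*Proof.* Work in one chart and put $S_j=\{e_1,\dots,e_j\}$. The Plücker coordinate of the row space at a basis $B$ of $M$ is a non-zero constant times $\prod_jx_j^{|B\setminus S_j|}$. The greedy basis minimizes all these exponents at once. After division by its monomial, the Plücker vector is polynomial and nowhere zero. So $\Pi$ extends analytically.

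On $x_j=0$, exactly those bases survive which meet $S_j$ in a basis of $M|S_j$. There $\Pi$ is block diagonal, and its blocks are the projections for $M|S_j$ and $M/S_j$.

Write $\omega_M=\sum_Jf_J\bigwedge_{j\in J}d\log x_j$, where the $f_J$ are analytic. On $x_j=0$ the trace is a sum over the two blocks. The form $d\log x_j$ does not occur in the first block of $\Theta$, and occurs as a scalar in the second. By (2), it does not occur in the trace. Hence $f_J$ vanishes on $x_j=0$ whenever $j\in J$, which proves smoothness. The block decomposition gives the formula for the restriction. ∎

If $|E|=m+1$, an ordering of $E$ orients $P_E$, and we define
$$I[M]=\int_{P_E}\omega_M.$$

**Proposition 3.3.** *The functional $I$ is a cocycle on $\overline C(\mathsf{Mat}_{\mathbb R,\pm1})$. It therefore defines a homomorphism $K_m(\mathsf{Mat}_{\mathbb R,\pm1})\otimes\mathbb Q\to\mathbb R$.*

*Proof.* If $M=M_1\oplus M_2$ with both summands non-empty, then $\omega_M=\omega_{M_1}+\omega_{M_2}$. Each term is pulled back from a space of dimension less than $m$, so $I[M]=0$.

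Now let $|E|=m+2$ and apply Stokes' theorem to $\omega_M$ on $P_E$. For dimension reasons, $\omega_{M|S}$ contributes only if $S=E\setminus\{e\}$, and $\omega_{M/S}$ only if $S=\{e\}$. For $e=e_j$, these facets are the ends $s_e\to0$ and $s_e\to\infty$. Up to one overall sign, their orientations are $(-1)^{j-1}$ and $(-1)^j$ times that of $P_{E\setminus\{e\}}$. Hence $I(d[M])=0$. ∎

**Theorem 3.4** (Brown–Schnetz [BS]). *Let $r\geq3$ be odd and $m=2r-1$. For the unimodular representation of the wheel,*
$$I[W_r]=\pm\,r\binom{2r}{r}\zeta(r)\neq0.$$

In [BS], the matrix $X$ is the Laplacian on the cycle space of the graph, which corresponds to the dual configuration. Since wheels are self-dual, (M1) shows that this affects at most the sign.

## 4. $K$-theory of graphic matroids

In this section we bound the homology of $\overline C(\mathsf{Gr})$ from above, and then use the regulator to prove Theorem 3.

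### 4.1. Deletion complexes

Filter $\overline C(\mathsf{Gr})$ by rank, and let $\overline C^{(r)}$ be the graded piece of rank $r$. In a connected matroid with at least two elements, deleting an element preserves the rank and contracting it lowers the rank. The differential of $\overline C^{(r)}$ is therefore given by deletion alone.

Matroids with a series or parallel pair are zero. So $\overline C^{(0)}$ and $\overline C^{(1)}$ are spanned by a loop and a coloop, both in degree one, and $\overline C^{(2)}=0$. For $r\geq3$, only simple matroids contribute.

Fix $r\geq3$ and put $n=r+1$. Let $V\subset\mathbb F_2^n$ be the space of vectors of even weight. Identify the edge set $K_n$ of the complete graph with the vectors of weight two. We treat two cases in parallel.

* In the *matroid case*, $\Omega=V\setminus\{0\}$ and $G=GL(V)$.
* In the *graph case*, $\Omega=K_n$ and $G=\Sigma_n$.

In either case, let $\mathcal S$ be the set of subsets of $\Omega$ which span $V$ and whose matroid is connected and graphic. In the graph case these are the $2$-connected simple graphs on $n$ labelled vertices.

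Let $D$ be the rational chain complex with a generator of degree $|S|$ for each $S\in\mathcal S$, oriented by an ordering of $S$. Its differential deletes elements, and terms outside $\mathcal S$ are dropped. We write $D^{\mathrm{mat}}$ and $D^{\mathrm{gr}}$ to distinguish the two cases. By (M1),
$$\overline C^{(r)}=(D^{\mathrm{mat}})_{GL(V)}.\tag{3}$$
Taking coinvariants of a finite group is exact over $\mathbb Q$, so it commutes with homology.

We will use one elementary principle repeatedly. Suppose that a complex of this kind is spanned by a family of sets, and that for some fixed $v$, the set $S\setminus\{v\}$ belongs to the family if and only if $S\cup\{v\}$ does. Then the complex is the cone of an isomorphism, and so is acyclic. We say that $v$ can be *toggled*.

**Definition.** A non-zero vector $v\in V$ is a *cut point* of a subset $S\subset V$ if there are subspaces $V_1,V_2$ of dimension at least two with
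$$V_1+V_2=V,\qquad V_1\cap V_2=\langle v\rangle,\qquad S\subset V_1\cup V_2.$$

If $S\in\mathcal S$ has such a cut point, connectedness forces $S\cap V_1$ to span $V_1$ and $S\setminus V_1$ to span $V_2$. These two sets then form a $2$-separation. Conversely, the spans of the two sides of a $2$-separation meet in a cut point. So $S\in\mathcal S$ is $3$-connected if and only if it has no cut point. For a graph, an edge $xy\in K_n$ is a cut point whenever removing the vertices $x$ and $y$ disconnects the graph.

**Lemma 4.1.** *Let $v\in\Omega$ be a cut point of $S\subset\Omega$. Then $S\setminus\{v\}\in\mathcal S$ if and only if $S\cup\{v\}\in\mathcal S$.*

*Proof.* Suppose that $S\cup\{v\}\in\mathcal S$. Its contraction by $v$ is disconnected, so its deletion is connected by (M2). The deletion spans $V$, since $v$ is not a coloop.

Conversely, suppose that $S\setminus\{v\}\in\mathcal S$. It is a $2$-sum with basepoint $v$, and $S\cup\{v\}$ is the parallel connection of the two parts. This is connected, and it is graphic by (M3). ∎

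**Lemma 4.2.** *The complex $(D^{\mathrm{gr}})_{\Sigma_n}$ is acyclic.*

*Proof.* Write $B_n$ for the complex of $2$-connected graphs on $n\geq3$ vertices. We prove by induction the stronger statement $H_*(B_n)_{\Sigma_{n-1}}=0$, where $\Sigma_{n-1}$ fixes the last vertex $x$. For $n=3$, the only graph is the triangle, on whose edges a transposition acts by an odd permutation.

For $n\geq4$, filter $B_n$ by the number of edges of the graph $S'$ obtained by removing $x$. The graph $S'$ is connected. The corresponding summand of the associated graded complex is spanned by the possible sets of neighbours of $x$.

If $S'$ has a cut vertex $c$, then the edge $xc$ can be toggled by Lemma 4.1, and the summand is acyclic. If $S'$ is $2$-connected, the possible sets of neighbours are all sets of size at least two. The homology of the summand is then $\mathrm{St}=\ker(\mathbb Q^{n-1}\to\mathbb Q)$, in degree two. The spectral sequence gives a $\Sigma_{n-1}$-equivariant isomorphism
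$$H_*(B_n)\simeq H_{*-2}(B_{n-1})\otimes\mathrm{St}.$$
Since $\mathrm{St}$ is a summand of the permutation module $\mathbb Q^{n-1}$, the coinvariants are a summand of $H_{*-2}(B_{n-1})_{\Sigma_{n-2}}=0$. ∎

### 4.2. Reduction to $3$-connected matroids

For $S\in\mathcal S$, define a simplicial complex
$$\Delta(S)=\{P\subset\Omega\ :\ \text{every }v\in P\text{ is a cut point of }S\cup P\}.$$
It contains the empty set, and it contains nothing else if $S$ is $3$-connected. If $S'\subset S$, then $\Delta(S)\subset\Delta(S')$.

**Lemma 4.3.** *If $S\in\mathcal S$ is neither $3$-connected nor a circuit, then $\Delta(S)$ is a cone.*

*Proof.* Since $S$ is simple of rank at least three, it is not a cocircuit. By (M4), it has a $2$-separation $(X_1,X_2)$ crossed by no other. Put $V_a=\langle X_a\rangle$ for $a=1,2$, and let $v$ be the non-zero vector of $V_1\cap V_2$.

We first check that $v\in\Omega$ in the graph case. Form the multigraph whose nodes are the components of the subgraphs $X_1$ and $X_2$, and whose edges are their shared vertices. The equation $\dim V_1+\dim V_2=r+1$ says that it has as many edges as nodes. It is connected, and every node has degree at least two because $S$ is $2$-connected. So it is a cycle. If its length were at least four, the union of two adjacent components would be one side of a $2$-separation crossing $(X_1,X_2)$. Its length is therefore two, and $v$ is the edge joining the two shared vertices.

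Now let $P\in\Delta(S)$ and $w\in P$. Choose subspaces $U_1,U_2$ exhibiting $w$ as a cut point of $S\cup P$. The sets $Y_1=S\cap U_1$ and $Y_2=S\setminus U_1$ span $U_1$ and $U_2$, and form a $2$-separation. It does not cross $(X_1,X_2)$. After renumbering the sides of both separations, we have $X_1\subset Y_1$ and $Y_2\subset X_2$. Hence
$$v\in V_1\subset U_1,\qquad w\in U_2\subset V_2.$$
The first inclusion shows that $w$ is a cut point of $S\cup P\cup\{v\}$. The second, applied to every $w\in P$, shows that $v$ is one too. So $P\cup\{v\}\in\Delta(S)$. ∎

Let $\widetilde D$ be the complex spanned by pairs $(S,P)$ with $S\in\mathcal S$ and $P\in\Delta(S)$. Such a pair has degree $|S|+|P|$ and is oriented by orderings of $S$ and $P$. The differential removes an element from $S$ or from $P$, and again terms with $S\notin\mathcal S$ are dropped.

Let $Z\subset\widetilde D$ be the subcomplex in which $S$ is a circuit. Let $T$ be the quotient of $D$ spanned by the $3$-connected sets.

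**Proposition 4.4.** *In both cases there is a $G$-equivariant long exact sequence*
$$\cdots\to H_j(Z)\to H_j(D)\to H_j(T)\to H_{j-1}(Z)\to\cdots.$$

*Proof.* The pairs with $P=\emptyset$ span a copy of $D$ in $\widetilde D$. Filter $\widetilde D/D$ by $|P|$. For fixed non-empty $P$, the condition $P\in\Delta(S)$ depends only on $S\cup P$. By Lemma 4.1, any $v\in P$ can be toggled in $S$. So $D\to\widetilde D$ is a quasi-isomorphism.

Let $N\subset\widetilde D$ be the subcomplex in which $S$ is not $3$-connected. Then $\widetilde D/N=T$, and $Z\subset N$ because a circuit in $\mathcal S$ has $n\geq4$ elements. Filter $N/Z$ by $|S|$. The graded pieces are sums of shifted augmented chain complexes of the $\Delta(S)$, which are acyclic by Lemma 4.3. So $Z\to N$ is a quasi-isomorphism, and the exact sequence follows. ∎

**Proposition 4.5.** *Let $r\geq3$. Then $H_j(\overline C^{(r)})=0$ unless $r$ is odd and $j=2r$, in which case it has dimension at most one.*

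*Proof.* We first describe $Z$. The cut points of a circuit $S$ are the sums $\sum_{e\in X}e$ with $2\leq|X|\leq n-2$. Such a sum determines the partition $\{X,S\setminus X\}$. A set of cut points in $\Omega$ lies in $\Delta(S)$ exactly when its partitions are pairwise non-crossing.

Consider the matroid case, and let $(S,P)$ be a generator of $Z^{\mathrm{mat}}$. Choose a part $X$ which is minimal among all parts of the partitions in $P$, or take $X=S$ if $P$ is empty. No partition in $P$ splits $X$. The transposition of two elements of $X$ extends to an element of $GL(V)$ which fixes $P$ pointwise and reverses the orientation of $(S,P)$. Hence $(Z^{\mathrm{mat}})_{GL(V)}=0$.

Combining this with (3), Proposition 4.4, (M5) and Lemma 4.2, we obtain
$$H_j(\overline C^{(r)})\simeq H_j(T^{\mathrm{mat}})_{GL(V)}\simeq H_j(T^{\mathrm{gr}})_{\Sigma_n}\simeq H_{j-1}(Z^{\mathrm{gr}})_{\Sigma_n}.$$

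In the graph case, a circuit $S$ is an $n$-gon, and $\Delta(S)$ is the complex of its sets of non-crossing diagonals. This is the boundary of the simplicial associahedron, a sphere of dimension $n-4$ [Le]. Its fundamental cycle is a signed sum of all triangulations. The group $\Sigma_n$ permutes the $n$-gons transitively. So $H_*(Z^{\mathrm{gr}})$ is concentrated in degree $n+(n-3)=2r-1$, and is induced from a character of the dihedral group. Its coinvariants have dimension at most one.

Finally, let $r$ be even, so that $n$ is odd. Take the triangulation by all diagonals from one vertex. The reflection fixing that vertex preserves the triangulation and fixes exactly one of its $2n-3$ sides and diagonals. It thus acts on them by $n-2$ transpositions, an odd number. The character is therefore non-trivial, and the coinvariants vanish. ∎

### 4.3. Comparison with the integers

We now arrive at the main result.

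**Theorem 4.6.** *Let $i\geq1$. The groups $K_i(\mathsf{Gr})$ and $K_i(\mathsf{Gr}^\pm)$ are finitely generated, and the homomorphisms*
$$K_i(\mathsf{Gr})\longleftarrow K_i(\mathsf{Gr}^\pm)\longrightarrow K_i(\mathbb Z)$$
*have finite kernel and cokernel. If $i=2r-1$ with $r\geq3$ odd, all three groups have rank one and are rationally generated by the class of $W_r$. Otherwise they are finite.*

*Proof.* Finite generation follows from Proposition 3.1. Since $\overline C(\mathsf{Gr}^\pm)\simeq\overline C(\mathsf{Gr})$, the same proposition shows that the left-hand map is a rational isomorphism.

Apply Proposition 4.5 to the spectral sequence of the rank filtration, which is finite in each degree. It shows that $K_i(\mathsf{Gr}^\pm)\otimes\mathbb Q$ vanishes unless $i=2r-1$ with $r\geq3$ odd, and that in this case it has dimension at most one. By Quillen [Q2] and Borel [Bo], the group $K_i(\mathbb Z)$ is finitely generated, of rank one in exactly these degrees and finite in all other positive degrees.

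It remains to show that the cycle $[W_r]$ has non-zero image in $K_{2r-1}(\mathbb Z)\otimes\mathbb Q$. Consider the commutative square
$$\begin{array}{ccc}K_{2r-1}(\mathsf{Gr}^\pm)\otimes\mathbb Q&\longrightarrow&K_{2r-1}(\mathsf{Mat}_{\mathbb R,\pm1})\otimes\mathbb Q\\ \downarrow&&\downarrow\\ K_{2r-1}(\mathbb Z)\otimes\mathbb Q&\longrightarrow&K_{2r-1}(\mathbb R)\otimes\mathbb Q.\end{array}$$
The image of $[W_r]$ in the upper right corner is non-zero, by Proposition 3.3 and Theorem 3.4. The right vertical map is an isomorphism by Theorem 2.3, because $K_{2r-1}(\mathbb F_1[\{\pm1\}])=\pi^s_{2r-1}(B\{\pm1\}_+)$ is finite. So the image of $[W_r]$ in the lower left corner is non-zero. ∎

**Corollary 4.7.** *For every $i\geq0$, the base change map $K_i(\mathsf{Reg}^\pm)\to K_i(\mathbb Z)$ has finite cokernel. For $i\geq 1$, the subcategory $\mathsf{Gr}^\pm$ provides a rational splitting.*

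*Proof.* For $i=0$ the map is the rank, which is surjective. For $i\geq1$, the rational isomorphism of Theorem 4.6 factors through $K_i(\mathsf{Reg}^\pm)\otimes\mathbb Q$. ∎

**Example.** The complete graph on four vertices is the wheel $W_3$. It generates $K_5(\mathbb Z)\otimes\mathbb Q$ and has regulator $\pm60\,\zeta(3)$. Theorem 2 predicts that it becomes a boundary among binary matroids, and the Fano plane $F_7$ exhibits this. All its single-element deletions are isomorphic to $W_3$, all its single-element contractions have parallel pairs, and its automorphism group acts transitively by even permutations. Hence $d[F_7]=\pm7[W_3]$.
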